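\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand*{\thesubsection}{\thesection\alph{subsection}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\co}{\operatorname{co}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\nm}[1]{\lVert #1\rVert}

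\begin{document}

\title[Positive $\ell_p$-space contractions]{Does every positive $\ell_p$-space contraction have a non-trivial invariant subspace?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the answer is negative. We construct one infinite matrix with strictly positive entries, and with row and column sums at most $1$, which has no non-trivial closed invariant subspace on any of the spaces $\ell_p$, $1\le p<\infty$, or $c_0$. In particular, the Invariant Subspace Problem for matrices with non-negative entries acting on $\ell_2$ has a negative solution.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $X$ is one of the spaces $\ell_p$, $1\le p<\infty$, or $c_0$. The scalars are complex unless we say otherwise, and subspaces are closed. An operator $T$ on $X$ is \emph{positive} if its matrix in the canonical basis has non-negative entries. It is \emph{transitive} if its only invariant subspaces are $\{0\}$ and $X$, that is, if every non-zero vector is cyclic for $T$.

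Transitive operators were first constructed by Enflo \cite{En} and by Read, whose examples include operators on $\ell_1$ and on $c_0$ (\cite{R1}, \cite{R2}). The reflexive case resisted for a long time. This led Grivaux, Matheron and Menet \cite{GMM} to study a generic version of the problem: does a \emph{typical} contraction on $X$, in the sense of Baire category, have a non-trivial invariant subspace? Gillet \cite{Gi} carried this programme over to positive contractions, and obtained affirmative answers on $\ell_1$ and $\ell_2$.

Behind the generic question for positive contractions lies an older one, which is our subject: \emph{does every positive operator on $X$ have a non-trivial invariant subspace?} It is a central case of the Invariant Subspace Problem for positive operators on Banach lattices, for which an affirmative answer has been conjectured; see \cite{AAST} and \cite[Chapter 10]{AA}. There is real evidence on that side. Abramovich, Aliprantis and Burkinshaw \cite{AAB} proved that a positive operator on $\ell_p$ has a non-trivial invariant subspace as soon as it is quasinilpotent at some non-zero positive vector. Tridiagonal matrices with positive entries were treated by Grivaux \cite{Gr}. In the other direction, Sirotkin \cite{Si} modified Read's example to obtain a transitive operator on $\ell_1$ with a single negative entry.

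Very recently, a transitive operator on the Hilbert space was constructed in \cite{Cl}. Badea \cite{Ba} gave a self-contained account of this \emph{coupled-block construction}, with real and quasinilpotent versions, and Mathur and Gupta \cite{MG} adapted it to the function spaces $L_p$, $1<p<\infty$. These results do not decide the question above. They are built from nilpotent matrices, and a nilpotent matrix with non-negative entries is triangular up to a permutation. By \cite{AAB}, a quasinilpotent transitive operator on $\ell_p$ can never be positive. To our knowledge, the question has remained open for every $1<p<\infty$, including $p=2$.

\subsection{Notations}
Let $A=(a_{kl})$ be a finite or infinite matrix.

\smallskip
- Inequalities between matrices are entrywise, $|A|:=(|a_{kl}|)$, and $A$ is \emph{strictly positive} if all its entries are $>0$. We write $A^{[m]}$ for the direct sum of $m$ copies of $A$. The sizes of the matrices $I$ and $0$ are determined by the context.

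\smallskip
- For $1\le p\le\infty$, we write $\nm{\cdot}_p$ for the $\ell_p$-norm and for the associated operator norm, and $p'$ for the conjugate exponent. The value $p=\infty$ corresponds to $X=c_0$. We identify $\C^d$ with the span of the first $d$ basis vectors of $X$.

\smallskip
- We set $\tn A:=\max\bigl(\sup_k\sum_l|a_{kl}|,\ \sup_l\sum_k|a_{kl}|\bigr)$, and we write $A\approx_\theta B$ if $\tn{A-B}\le\theta$. This norm is submultiplicative, the norm of a direct sum is the supremum of the norms of the summands, and $|a_{kl}|\le\nm A_p\le\tn A$ for every $p$.

\smallskip
- If $A$ is a finite square matrix, $\co(A)$ is the convex hull of its spectrum $\sigma(A)$, and
\[
\cN(A):=\{f(A)\,;\ f\text{ is a polynomial vanishing on }\sigma(A)\}
\]
is the space of nilpotent elements of the algebra generated by $A$ and $I$.

\section{Main results}

Our main theorem treats all the spaces $X$ at once.

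\begin{theorem}\label{main}
There is a strictly positive infinite matrix $T$, with all row and column sums at most $1$, such that the following holds for $X=\ell_p$, $1\le p<\infty$, and for $X=c_0$: the contraction defined by $T$ on $X$ has no non-trivial invariant subspace, and its spectrum is contained in $[0,1]$.
\end{theorem}

The same matrix is then transitive on the real spaces, since an invariant subspace $E$ of the real space gives the invariant subspace $E+iE$ of the complex one. Replacing $T$ by $(1-\eps)I+\eps T$, we get the following.

\begin{corollary}
On each of the real or complex spaces $\ell_p$, $1\le p<\infty$, and $c_0$, there are transitive positive contractions arbitrarily close in norm to the identity. In particular, there is a matrix with non-negative entries which defines a bounded operator on $\ell_2$ without non-trivial invariant subspaces.
\end{corollary}

Note also that the transpose of $T$ acts on $c_0$. Hence $T$, acting on $\ell_1$, is a transitive operator which is the adjoint of a positive operator.

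\smallskip
From the coupled-block construction of \cite{Cl}, as presented in \cite{Ba}, we take the following scheme. At each step, the current matrix is copied into several \emph{slots}. The slots are joined into one Jordan chain by a small perturbation. To show that a vector is cyclic, one uses polynomials which act independently in the different slots. We use no result from these papers. Three further ideas are needed.

The first one produces positivity. Any small perturbation of a direct sum of strictly positive matrices becomes similar to a strictly positive matrix after adding a \emph{symmetric} summand (Lemma \ref{pos}). This summand has real spectrum, and it carries the Perron eigenvalue.

The second one deals with the resulting loss of nilpotency. All spectra are kept real, and the eigenvalues are brought together with the help of new diagonal entries (Lemma \ref{merge}). These entries are harmless, because the polynomials we use can be taken uniformly small on $[0,1]$ (Lemma \ref{small}).

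The third one makes the argument work on sequence spaces, and for all $p$ simultaneously. At each step we keep \emph{two} similar non-negative matrices, one for the first coordinates of $X$ and one for the remaining ones (Section \ref{S4}). The averaging argument of \cite{Cl} is replaced by an estimate on Lipschitz constants (Section \ref{S5}).

Theorem \ref{main} is proved in Section \ref{S6}. Apart from linear algebra, the proof uses only the theorems of Perron and Weierstrass, and Whitney's spectral theorem for $\mathcal C^1$ maps. Section \ref{S7} contains some questions.

\section{Some facts about finite matrices}\label{S3}

\subsection{Polynomials which are small on an interval}

\begin{lemma}\label{small}
Let $D$ be a square matrix with $\sigma(D)\subseteq[0,1]$, and let $\eta>0$. There is a linear map $A\mapsto f_A$ from $\cN(D)$ into $\C[z]$ such that
\[
f_A(D)=A\qquad\text{and}\qquad\sup_{[0,1]}|f_A|\le\eta\nm A_p\quad\text{for every }p .
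\]
Moreover, for every $r>0$ there is a constant $C$ such that
\begin{equation}\label{lip}
\tn{f_A(B)-f_A(B')}\le C\,\nm A_p\,\tn{B-B'}
\end{equation}
for all $A$ and $p$, and all finite or infinite matrices $B,B'$ with $\tn B,\tn{B'}\le r$.
\end{lemma}

\begin{proof}
Since $\cN(D)$ is finite-dimensional, it is enough to write each element $A$ of a basis as $f(D)$, with $f$ arbitrarily small on $[0,1]$. Write $A=h(D)$, where $h$ vanishes on $\sigma(D)$, and let $q$ be the minimal polynomial of $D$. On $[0,1]$, the function $h$ is a uniform limit of continuous functions vanishing near $\sigma(D)$. Such a function has the form $qg$ with $g$ continuous. By the Weierstrass theorem, $f:=h-qg$ is therefore as small as we wish for a suitable polynomial $g$. Inequality \eqref{lip} follows from $\tn{B^n-B'^n}\le nr^{n-1}\tn{B-B'}$.
\end{proof}

\begin{fact}\label{hermite}
Let $Y=Y_0\oplus\dots\oplus Y_m\oplus S$, where the spectra of the $Y_i$ are pairwise disjoint and $S$ is diagonalizable. If $A_i\in\cN(Y_i)$ for all $i$, then $A_0\oplus\dots\oplus A_m\oplus0\in\cN(Y)$.
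\end{fact}

\begin{proof}
Write $A_i=h_i(Y_i)$ with $h_i$ vanishing on $\sigma(Y_i)$. Choose a polynomial $f$ which agrees with $h_i$ to a high order at each point of $\sigma(Y_i)$, and vanishes at the other eigenvalues of $Y$. Then $f(Y_i)=A_i$. Also $f$ vanishes on all of $\sigma(S)$, so that $f(S)=0$.
\end{proof}

\subsection{Merging eigenvalues}
The next lemma is in the spirit of the classical results on approximation by nilpotent operators (see \cite{He}). We need a version for the norm $\tn\cdot$, in which the added summand is diagonal.

\begin{lemma}\label{merge}
Let $A$ be a real square matrix whose spectrum is contained in an interval $\mathcal I\subseteq\R$. Let $\lambda_*\in\mathcal I$ and $\eps>0$. There exist a finite diagonal matrix $\Lambda$ with entries in $\mathcal I$ and a real matrix $R$ with $\tn R\le\eps$, such that $\sigma\bigl((A\oplus\Lambda)+R\bigr)=\{\lambda_*\}$.
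\end{lemma}

\begin{proof}
We start with a single nilpotent matrix.

\begin{claim}\label{nil}
There is a real nilpotent matrix $N=\left(\begin{smallmatrix}1&c\\ b&N_0\end{smallmatrix}\right)$, where $c$ is a row and $b$ is a column, such that $\tn{N_0}\le3$ and $\tn b$, $\tn c$ are as small as we wish.
\end{claim}

\begin{proof}[Proof of Claim \ref{nil}]
Let $N$ be multiplication by $z$ on $\R[z]/(z^{L+1})$. Use the basis formed by $e:=1+z+\dots+z^L$ and $v_k:=2^{L/2-k}z^k$, $0\le k<L$. Then
\[
Ne=e-2^{-L/2}v_0,\qquad Nv_k=2v_{k+1}\quad(k<L-1),
\]
and $Nv_{L-1}=2^{1-L/2}e-\sum_{k<L}2^{k+1-L}v_k$. It remains to take $L$ large.
\end{proof}

Let $B$ be a real matrix with a real eigenvalue $\lambda$, and let $\mu\in\R$ with $|\lambda-\mu|\le\eps/6$. Choose a real eigenvector $e$ for $\lambda$ and a real row vector $\varphi$ with $\varphi e=1$. Set
\[
B':=\begin{pmatrix}B&(\lambda-\mu)\,ec\\ (\lambda-\mu)\,b\varphi&\mu I+(\lambda-\mu)N_0\end{pmatrix}.
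\]
The subspace spanned by $e$ and the new coordinates is invariant under $B'$, which acts on it as $\mu I+(\lambda-\mu)N$. On the quotient, $B'$ acts as $B$ does modulo $e$. So the eigenvalues of $B'$ are those of $B$, with one occurrence of $\lambda$ replaced by several occurrences of $\mu$. Moreover, $B'-(B\oplus\mu I)$ is the sum of $0\oplus(\lambda-\mu)N_0$, which has norm at most $\eps/2$, and of a remainder which is as small as we wish.

Define the height of $\lambda\in\mathcal I$ to be $\lceil6|\lambda-\lambda_*|/\eps\rceil$. Starting from $A$, apply the above operation repeatedly to an eigenvalue $\lambda\ne\lambda_*$ of maximal height, with $\mu$ between $\lambda$ and $\lambda_*$ and of smaller height. Each operation removes one eigenvalue of the current maximal height, so after finitely many of them only $\lambda_*$ is left. The terms $(\lambda-\mu)N_0$ act on disjoint sets of coordinates, so their sum has norm at most $\eps/2$. We choose the remainders so that their norms add up to at most $\eps/2$.
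\end{proof}

\subsection{Restoring positivity}
We say that a finite square matrix is \emph{block positive} if, up to a permutation of the coordinates, it is a direct sum of strictly positive matrices. The next lemma is related to Brauer's device \cite{Br} of modifying a matrix along a Perron vector. It is essential that $\eps$ does not depend on the size of $\Lambda$.

\begin{lemma}\label{pos}
Let $B$ be block positive, and let $\theta>0$. There is $\eps>0$ with the following property. For any finite (possibly empty) diagonal matrix $\Lambda\ge0$ and any real matrix $R$ of the size of $B\oplus\Lambda$ with $\tn R\le\eps$, one can find
\begin{itemize}
\item[-] a diagonal matrix $\Delta$ whose entries are eigenvalues of $B\oplus\Lambda$,
\item[-] a strictly positive symmetric matrix $S\approx_\theta\Delta$,
\item[-] a real invertible matrix $Z$ with $Z^{\pm1}\approx_\theta I$,
\end{itemize}
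such that $Z\bigl(((B\oplus\Lambda)+R)\oplus S\bigr)Z^{-1}$ is strictly positive.
\end{lemma}

\begin{proof}
Set $B_0:=B\oplus\Lambda$, and regard each entry of $\Lambda$ as a block of size $1$. Each block has strictly positive right and left Perron vectors, which we normalize to have inner product $1$; for the blocks of size $1$ we take both equal to $1$. Let $U$ be the matrix whose columns are the right vectors, $V$ the matrix whose rows are the left vectors, and $\Delta$ the diagonal matrix of Perron eigenvalues. Then
\[
U,V\ge0,\qquad VU=I,\qquad B_0U=U\Delta,\qquad VB_0=\Delta V,\qquad UV\ge\gamma_0I .
\]
Here $\gamma_0\in(0,1]$, $\tn U$ and $\tn V$ can be bounded in terms of $B$ alone. For $0<s<1$, set
\[
Z:=\begin{pmatrix}I&sU\\-sV&I\end{pmatrix},\qquad\text{so that}\qquad Z^{-1}=\frac1{1+s^2}\begin{pmatrix}(1+s^2)I-s^2UV&-sU\\ sV&I\end{pmatrix}.
\]
Fix $s$, depending only on $B$ and $\theta$, such that $Z^{\pm1}\approx_\theta I$. Note that $Z$ commutes with $B_0\oplus\Delta$. Let
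\[
U':=\begin{pmatrix}sU\\ I\end{pmatrix},\qquad V':=\begin{pmatrix}sV&I\end{pmatrix},\qquad R':=Z(R\oplus0)Z^{-1}.
\]
Then $U'V'\ge\gamma I$ with $\gamma:=s^2\gamma_0$, and for any matrix $C$ we have
\[
Z\bigl((B_0+R)\oplus(\Delta+C)\bigr)Z^{-1}=(B_0\oplus\Delta)+R'+(1+s^2)^{-1}U'CV' .
\]
Take $C:=(1+s^2)\gamma^{-2}(C_0+C_0^{\,t})+C_1$, where $C_0:=V'|R'|U'$ and $C_1$ is a strictly positive symmetric matrix with $\tn{C_1}\le\theta/2$. We have $\gamma^{-2}U'C_0V'\ge|R'|$. Also $U'C_1V'$ is strictly positive, since $U'$ has no zero row and $V'$ has no zero column. So the matrix displayed above is strictly positive. Finally, $S:=\Delta+C$ is symmetric and strictly positive, and $\tn C\le\theta$ if $\eps$ is small enough in terms of $B$, $s$ and $\theta$.
\end{proof}

\section{Models}\label{S4}

\begin{definition}
A \emph{model} of size $d$ is a triple $(H,D,J)$ of real $d\times d$ matrices such that $H$ and $D$ are block positive, $J$ is invertible, $D=JHJ^{-1}$, and $\sigma(D)\subseteq(0,1)$.
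\end{definition}

At each stage of the construction, our operator will be close to the direct sum of $H$, of infinitely many copies of $D$, and of a diagonal matrix.

\subsection{Perturbing a model}

\begin{lemma}\label{perturb}
Let $(H,D,J)$ be a model, and let $\theta>0$. There is $\eps>0$ with the following property. Let $\Lambda$ be a finite diagonal matrix with entries in $\co(D)$. Let $R$ be a real matrix with $\tn R\le\eps$ and $\sigma((D\oplus\Lambda)+R)\subseteq(0,1)$. Then there exist a model $(H',D',J')$, a real symmetric matrix $S$ with spectrum in $\co(D)+[-\theta,\theta]$, a diagonal matrix $\Lambda'$ with entries in $\co(D)$, and a real invertible matrix $Z$ such that
\[
D'=Z\bigl(((D\oplus\Lambda)+R)\oplus S\bigr)Z^{-1}
\]
and
\[
H'\approx_\theta H\oplus\Lambda',\quad D'\approx_\theta D\oplus\Lambda',\quad Z^{\pm1}\approx_\theta I,\quad (J')^{\pm1}\approx_\theta(J\oplus I)^{\pm1}.
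\]
\end{lemma}

\begin{proof}
Let $\theta'>0$ be small, and set $R_H:=(J\oplus I)^{-1}R(J\oplus I)$. If $\eps$ is small enough, independently of $\Lambda$, we may apply Lemma \ref{pos} with $\theta'$ to both $(H,\Lambda,R_H)$ and $(D,\Lambda,R)$. This gives $(\Delta_1,S_1,Z_1)$ and $(\Delta_2,S_2,Z_2)$ respectively. Set $S:=S_1\oplus S_2$ and $\Lambda':=\Lambda\oplus\Delta_1\oplus\Delta_2$. Extend $Z_1$ by the identity on the coordinates of $S_2$, and let $Z$ be $Z_2$ extended by the identity on the coordinates of $S_1$. Define $D'$ as in the statement, and
\[
H':=Z_1\bigl(((H\oplus\Lambda)+R_H)\oplus S\bigr)Z_1^{-1},\qquad J':=Z(J\oplus I)Z_1^{-1}.
\]
Then $D'=J'H'J'^{-1}$. Up to a permutation, each of $H'$ and $D'$ is the direct sum of two strictly positive matrices. Since $S$ is symmetric and $S\approx_{\theta'}\Delta_1\oplus\Delta_2$, its spectrum lies in $\co(D)+[-\theta',\theta']$. All the assertions follow if $\theta'$ and $\eps$ are small enough in terms of $(H,D,J)$ and $\theta$.
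\end{proof}

\subsection{Copying a model}
Let $(H,D,J)$ be a model of size $d$, let $k\ge1$, and set $m:=2k$. We define
\[
\wh H:=H\oplus D^{[m]},\qquad\wh D:=D^{[m+1]},
\]
and, for $x\in\C^d$ and $u=(u_1,\dots,u_m)\in(\C^d)^m$,
\begin{equation}\label{Jhat}
\wh J(x,u):=\bigl(Jx,\ (2^{-i}Jx+2^{-k}u_i)_{1\le i\le m}\bigr).
\end{equation}
Then $(\wh H,\wh D,\wh J)$ is a model, and
\begin{equation}\label{Jinv}
\wh J^{-1}(\xi_0,\dots,\xi_m)=\bigl(J^{-1}\xi_0,\ (2^k(\xi_i-2^{-i}\xi_0))_{1\le i\le m}\bigr).
\end{equation}
For $d'>(m+1)d$, we write a vector $v\in\C^{d'}$ as $v=(\xi,r)$ with $\xi=(\xi_0,\dots,\xi_m)\in(\C^d)^{m+1}$. The coordinates of $\xi_i$ form \emph{slot $i$}. Let $\wh\cN$ be the space of all matrices $A_0\oplus\dots\oplus A_m$ with $A_i\in\cN(D)$.

The next proposition contains all the algebra of the construction. Part (ii) says that polynomials can act independently in the slots. Part (iii) says that they can carry a vector from any slot to the preceding one.

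\begin{proposition}\label{algebra}
For every $\theta>0$, there exist a model $(H',D',J')$ of size $d'>(m+1)d$, a diagonal matrix $\Lambda$ and a real invertible matrix $Z$ such that, with $Y:=Z^{-1}D'Z$ and $K:=Z^{-1}J'$, the following properties hold.
\begin{enumerate}[\rm(i)]
\item The entries of $\Lambda$ and the eigenvalues of $D'$ lie in $\co(D)+[-\theta,\theta]$, and
\begin{gather*}
H'\approx_\theta\wh H\oplus\Lambda,\qquad D'\approx_\theta\wh D\oplus\Lambda,\qquad Z^{\pm1}\approx_\theta I,\\
J'\approx_\theta\wh J\oplus I,\qquad K^{\pm1}\approx_\theta(\wh J\oplus I)^{\pm1}.
\end{gather*}
\item There is a linear map $\Psi:\wh\cN\to\cN(Y)$ such that $\nm{\Psi(A)-(A\oplus0)}_p\le\theta\nm A_p$ for all $A$ and $p$.
\item Let $1\le i\le m$. Let $v\in\C^{d'}$ have a non-zero component in slot $i$, and let $w$ be supported in slot $i-1$. Then there is $A\in\cN(Y)$ such that $Av=w$ and $\ran A\subseteq\cN(Y)v$.
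\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta'>0$ be small in terms of $\theta$ and $(\wh H,\wh D,\wh J)$. We apply Lemma \ref{perturb} twice with this value, first to separate the slots and then to join them.

\smallskip
\emph{Step 1.} Choose very small numbers $\delta_0,\dots,\delta_m\in(0,\theta')$ such that the sets $\sigma(D)+\delta_i$ are pairwise disjoint. Apply Lemma \ref{perturb} to $(\wh H,\wh D,\wh J)$, with no diagonal summand and with $R=\delta_0I\oplus\dots\oplus\delta_mI$. We obtain a model $(H_1,D_1,J_1)$ with $D_1=Z_1Y_1Z_1^{-1}$, where
\[
Y_1=(D+\delta_0I)\oplus\dots\oplus(D+\delta_mI)\oplus S_1
\]
and $S_1$ is symmetric. By Fact \ref{hermite}, we have $A\oplus0\in\cN(Y_1)$ for every $A\in\wh\cN$. Lemma \ref{small} then provides polynomials $f_A$, depending linearly on $A\in\wh\cN$, such that
\[
f_A(Y_1)=A\oplus0\qquad\text{and}\qquad\sup_{[0,1]}|f_A|\le\tfrac\theta3\nm A_p .
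\]

\smallskip
\emph{Step 2.} Fix $\lambda_*\in\co(D_1)$. Apply Lemma \ref{merge}, with $\mathcal I=\co(D_1)$, to each of the $m+2$ summands of $Y_1$. This gives enlarged coordinate spaces $E_0,\dots,E_m,E_*$, where $E_i$ contains slot $i$. On each of them, the perturbed summand is $\lambda_*I$ plus a nilpotent matrix. We add further coordinate spaces $E'_m,\dots,E'_1$, on which we put the matrix $\lambda_*I$, and we arrange all these spaces in the order
\[
E_m,\ E'_m,\ E_{m-1},\ E'_{m-1},\ \dots,\ E_1,\ E'_1,\ E_0,\ E_* .
\]
The dimension $a_i$ of $E'_i$ is chosen to be the sum of the dimensions of all the spaces preceding it in this list.

In each of these spaces, choose a real basis in which the nilpotent part is strictly lower triangular. Concatenate these bases, in the above order, into a basis $(g_1,\dots,g_q)$. Now add a tiny multiple of the shift $g_l\mapsto g_{l+1}$, $g_q\mapsto0$, chosen so that all subdiagonal entries become non-zero. We obtain a real matrix
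\[
W=(Y_1\oplus\Lambda_1)+R_1=\lambda_*I+N ,
\]
where $\Lambda_1$ is diagonal with entries in $\co(D_1)$ and $N$ is a single nilpotent Jordan block. Moreover, $\ran N^a$ is spanned by the vectors $g_l$, $l>a$. Consequently, for $1\le i\le m$,
\begin{equation}\label{flag}
\text{every vector of $\ran N^{a_i}$ vanishes on slot $i$, and slot $i-1$ lies in $\ran N^{2a_i}$.}
\end{equation}

The norm $\tn{R_1}$ can be made as small as we wish. We take it so small that, by \eqref{lip},
\begin{equation}\label{fA}
\tn{f_A(W)-f_A(Y_1\oplus\Lambda_1)}\le\tfrac\theta3\nm A_p\qquad\text{for all }A\in\wh\cN\text{ and all }p,
\end{equation}
and that Lemma \ref{perturb} applies to $(H_1,D_1,J_1)$, $\Lambda_1$ and $R:=(Z_1\oplus I)R_1(Z_1\oplus I)^{-1}$. That lemma yields a model $(H',D',J')$, a symmetric matrix $S$ and a matrix $Z_2$. With $Z:=Z_2(Z_1\oplus I)$, we have
\[
Y=Z^{-1}D'Z=W\oplus S .
\]
Let $\Lambda$ be the direct sum of the two diagonal matrices given by the two applications of Lemma \ref{perturb}. Then (i) holds if $\theta'$ was chosen small enough.

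\smallskip
\emph{Step 3.} By Fact \ref{hermite}, $\cN(Y)$ contains $f(N)\oplus0$ for every polynomial $f$ with $f(0)=0$. In particular, it contains
\[
\Psi(A):=\bigl(f_A(W)-f_A(\lambda_*)I\bigr)\oplus0 .
\]
We have $f_A(Y_1\oplus\Lambda_1)=A\oplus0\oplus f_A(\Lambda_1)$. Both $\nm{f_A(\Lambda_1)}_p$ and $|f_A(\lambda_*)|$ are at most $\frac\theta3\nm A_p$. Together with \eqref{fA}, this gives (ii).

To prove (iii), let $v_0\in\C^q$ be the component of $v$ in the space of $W$, and let $s$ be the largest integer such that $v_0\in\ran N^s$. By \eqref{flag}, we have $s<a_i$. Since $N$ is a single Jordan block,
\[
\{N^tf(N)v_0\,;\ f\in\C[z]\}=\ran N^{s+t}\qquad\text{for every }t\ge0 .
\]
So $\cN(Y)v$ contains $\ran N^{s+1}$ and, by \eqref{flag} again, $w=N^{2a_i-s}f(N)v_0$ for some polynomial $f$. The matrix $A:=N^{2a_i-s}f(N)\oplus0$ has the required properties, because $2a_i-s\ge s+1$.
\end{proof}

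\section{Controls}\label{S5}

\subsection{Choosing polynomials in a smooth way}
The polynomial given by Proposition \ref{algebra} (iii) cannot in general be chosen continuously in $v$. An approximate choice is possible, thanks to Whitney's spectral theorem (\cite{Wh}; see \cite[Chapter II, Theorem 1.3]{Ma} for the vector-valued statement). We use the following case.

\begin{theorem}[Whitney]\label{whitney}
Let $E$ and $E'$ be finite-dimensional real vector spaces. Let $\mathcal M$ be a linear subspace of $\mathcal C^1(E,E')$ which is stable under multiplication by real $\mathcal C^1$ functions, and let $g\in\mathcal C^1(E,E')$. Assume that for every $v\in E$, some element of $\mathcal M$ has the same value and the same derivative as $g$ at $v$. Then $g$ is a limit of elements of $\mathcal M$, uniformly on compact sets together with the first derivatives.
\end{theorem}

\begin{lemma}\label{division}
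Let $Y$ be as in Proposition \ref{algebra}. For $1\le i\le m$, let $w_i$ be a vector supported in slot $i-1$. Let $\chi_i$ be a real $\mathcal C^1$ function on $\C^{d'}$ which vanishes near each vector whose component in slot $i$ is zero. Then $g:=\sum_i\chi_iw_i$ is a limit, uniformly on compact sets together with the first derivatives, of maps $v\mapsto F(v)v$ with $F\in\mathcal C^1(\C^{d'},\cN(Y))$.
\end{lemma}

\begin{proof}
These maps form a space $\mathcal M$ as in Theorem \ref{whitney}. It is enough to check the pointwise condition for each term $\chi_iw_i$, at a point $v$ having a non-zero component in slot $i$. Choose $A\in\cN(Y)$ with $Av=w_i$ and $\ran A\subseteq\cN(Y)v$. There is a linear map $h\mapsto A_1(h)\in\cN(Y)$ such that $A_1(h)v=-Ah$. Setting $F(v+h):=A+A_1(h)$, we get
\[
F(v+h)(v+h)=w_i+A_1(h)h=w_i+O(\nm h^2).
\]
So the element of $\mathcal M$ associated with $\chi_iF$ agrees with $\chi_iw_i$ to first order at $v$.
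\end{proof}

\subsection{The inductive step}

\begin{definition}
Let $D$ be a $d\times d$ matrix, $1\le p\le\infty$ and $M\ge1$. A \emph{$p$-control of size $M$} for $D$ is a map $F:\C^d\to\cN(D)$ which, for the norms $\nm\cdot_p$, is bounded by $M$, is $M$-Lipschitz, and vanishes outside the ball of radius $M$. We set
\[
G_F(v):=F(v)v,\qquad b(F):=\sup_v\nm{F(v)}_p,
\]
and we denote by $\ell(F)$ the Lipschitz constant of $G_F$ for $\nm\cdot_p$. If $D$ belongs to a model $(H,D,J)$, we also set
\[
\Gamma_F(x):=J^{-1}G_F(Jx).
\]
\end{definition}

Note that $\Gamma_F(x)=f(H)x$ for any polynomial $f$ such that $f(D)=F(Jx)$. We will also use the following observation.

\begin{fact}\label{product}
If a matrix-valued map $O$ is bounded by $b$, is $L$-Lipschitz, and vanishes outside the ball of radius $r$, then $v\mapsto O(v)v$ is bounded by $br$ and is $(Lr+b)$-Lipschitz.
\end{fact}

\begin{proof}
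Write $O(v)v-O(v')v'=(O(v)-O(v'))v+O(v')(v-v')$. We may assume that $\nm v\le r$, since the left-hand side is zero if both vectors lie outside the ball.
\end{proof}

In the next statement, a vector $x'\in\C^{d'}$ is written as $x'=(x,u,r)$, with $x\in\C^d$ and $u\in(\C^d)^m$. Part (d) creates a control which sends $x'$ close to a prescribed vector $z$, and part (c) allows us to carry a control over to the next model.

\begin{proposition}\label{step}
Let $(H,D,J)$ be a model of size $d$, and let $M\ge1$ and $\tau>0$. Let $\Phi$ be a finite set of linear functionals on $\C^d$, and let $\cZ$ be a finite subset of $\C^d$. There exist $m\ge1$, a model $(H',D',J')$ of size $d'>(m+1)d$, a diagonal matrix $\Lambda$ and a number $M'\ge1$ such that the following holds for every $1\le p\le\infty$.
\begin{enumerate}[\rm(a)]
\item We have $H'\approx_\tau H\oplus D^{[m]}\oplus\Lambda$ and $D'\approx_\tau D^{[m+1]}\oplus\Lambda$. The entries of $\Lambda$ and the eigenvalues of $D'$ lie in $\co(D)+[-\tau,\tau]$.
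\item There is $\rho\ge1$ such that, for all $x'\in\C^{d'}$ and $z\in\C^d$,
\[
\nm{J'x'}_p\ge\rho\nm{Jx}_p-\tau\nm{x'}_p\quad\text{and}\quad\nm{J'(z,0,0)}_p\le\rho\nm{Jz}_p+\tau\nm z_p .
\]
\item For every $p$-control $F$ of size $M$ for $D$, there is a $p$-control $F'$ of size $M'$ for $D'$ such that $b(F')\le b(F)+\tau$, $\ell(F')\le\ell(F)+\tau$ and, whenever $\nm{x'}_p\le1$,
\[
\nm{\Gamma_{F'}(x')-(\Gamma_F(x),w,0)}_p\le\tau\quad\text{for some $w$ with }\nm w_p\le\ell(F)\nm u_p .
\]
\item Let $\varphi\in\Phi$ and $z\in\cZ$, and set $\ell:=4\nm\varphi_{p'}\nm{Jz}_p$. There is a $p$-control $F'$ of size $M'$ for $D'$ such that $\ell(F')\le\ell+\tau$ and, whenever $\nm{x'}_p\le1$ and $|\varphi(Jx)|\ge2$,
\[
\nm{\Gamma_{F'}(x')-(z,w,0)}_p\le\tau\quad\text{for some $w$ with }\nm w_p\le\ell\nm u_p .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $k$ so large that
\begin{equation}\label{k}
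2^{-k}\le\tau/2,\qquad2^{-k}\nm{Jz}_1\le\tau/2\quad(z\in\cZ),\qquad2^{1-k}\nm\varphi_1\le1\quad(\varphi\in\Phi),
\end{equation}
and set $m:=2k$. We will choose a large number $R\ge\tn{\wh J}+2$, and then a small number $\theta\le\min(1,\tau/2)$. Let $(H',D',J')$, $\Lambda$, $Z$, $Y$, $K$ and $\Psi$ be given by Proposition \ref{algebra} for this $\theta$. Then (a) holds. By \eqref{Jhat} and \eqref{k}, so does (b), with $\rho:=\nm{(2^{-i})_{0\le i\le m}}_p$.

Below, $C$ denotes constants depending only on the data of the proposition and on $k$, and $C_R$ denotes constants which may also depend on $R$. None of them depends on $p$, $\theta$ or $F$. Fix $p$, and let
\[
\psi(v):=\min\bigl(1,\ (2-\nm v_p/R)^+\bigr),\qquad v\in\C^{d'}.
\]
This function is $(1/R)$-Lipschitz. It equals $1$ on the ball of radius $R$ and vanishes outside the ball of radius $2R$.

In each of the cases (c) and (d), we will define a map $g$ from $(\C^d)^{m+1}$ into itself which is bounded by $C$ and is $\ell$-Lipschitz with $\ell\le C$; in case (c), $\ell$ stands for $\ell(F)$. We will also define a $p$-control $F_1$ for $Y$, whose size is bounded independently of $p$, $F$, $\varphi$ and $z$, such that
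\begin{equation}\label{E}
G_{F_1}(v)=\psi(v)\,(g(\xi),0)+E(v)\qquad\text{for }v=(\xi,r),
\end{equation}
where $E$ is bounded by $C_R\theta$ and is $C_R\theta$-Lipschitz.

Assume that this has been done, and set $F'(v):=ZF_1(Z^{-1}v)Z^{-1}$. This is a $p$-control for $D'$, of some size $M'$ independent of $p$, $F$, $\varphi$ and $z$. We have $G_{F'}=Z\circ G_{F_1}\circ Z^{-1}$, so
\[
\ell(F')\le(1+\theta)^2(\ell+C/R+C_R\theta)\le\ell+\tau
\]
provided that $R$ is large enough and then $\theta$ is small enough. Moreover, $\Gamma_{F'}(x')=K^{-1}G_{F_1}(Kx')$. If $\nm{x'}_p\le1$, then $\nm{Kx'}_p\le R$, so $\psi(Kx')=1$. Since $K^{\pm1}\approx_\theta(\wh J\oplus I)^{\pm1}$, it follows from \eqref{E} that
\begin{equation}\label{head}
\bigl\lVert\Gamma_{F'}(x')-\bigl(\wh J^{-1}g(\wh J(x,u)),0\bigr)\bigr\rVert_p\le C_R\theta\le\tau/2
\end{equation}
if $\theta$ is small enough. It remains to define $g$ and $F_1$, and to compute $\wh J^{-1}g\wh J$.

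\smallskip
\emph{Case} (c). Set $\wh F(\xi):=\bigoplus_{i=0}^mF(2^i\xi_i)\in\wh\cN$ and
\[
g(\xi):=\wh F(\xi)\xi=\bigl(2^{-i}G_F(2^i\xi_i)\bigr)_{0\le i\le m}.
\]
The map $\wh F$ is bounded by $b(F)\le M$ and is $2^mM$-Lipschitz. By Fact \ref{product}, $g$ is bounded by $C$ and $\ell(F)\le2M^2$. Since we use $\ell_p$-sums, $g$ is $\ell(F)$-Lipschitz. Define
\[
F_1(v):=\psi(v)\,\Psi(\wh F(\xi)).
\]
By Proposition \ref{algebra} (ii), the map $O(v):=\psi(v)\bigl(\Psi(\wh F(\xi))-(\wh F(\xi)\oplus0)\bigr)$ is bounded by $C\theta$ and is $C\theta$-Lipschitz. It vanishes outside the ball of radius $2R$. So \eqref{E} holds with $E(v)=O(v)v$, by Fact \ref{product}. Also, $b(F')\le(1+\theta)^3b(F)\le b(F)+\tau$ for small $\theta$.

By \eqref{Jhat} and \eqref{Jinv}, we have $\wh J^{-1}g(\wh J(x,u))=(\Gamma_F(x),w)$, where
\[
w_i=2^{k-i}\bigl(G_F(Jx+2^{i-k}u_i)-G_F(Jx)\bigr),\qquad1\le i\le m .
\]
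Hence $\nm{w_i}_p\le\ell(F)\nm{u_i}_p$, and (c) follows from \eqref{head}.

\smallskip
\emph{Case} (d). Fix a $2$-Lipschitz $\mathcal C^1$ function $\chi:\C\to[0,1]$ which vanishes near $0$ and satisfies $\chi(t)=1$ for $|t|\ge1$. Define $g$ by
\[
g(\xi)_{i-1}:=2^{1-i}\chi\bigl(\varphi(2^i\xi_i)\bigr)\,Jz\quad(1\le i\le m),\qquad g(\xi)_m:=0 .
\]
This map is bounded by $C$, and it is $\ell$-Lipschitz with $\ell=4\nm\varphi_{p'}\nm{Jz}_p$. By Lemma \ref{division}, there is a $\mathcal C^1$ map $F_0:\C^{d'}\to\cN(Y)$ such that $v\mapsto F_0(v)v-(g(\xi),0)$ is bounded by $\theta$ and is $\theta$-Lipschitz on the convex set $\{\nm v_\infty\le2R\}$. We may require this for all the norms $\nm\cdot_p$ at once, since they are uniformly equivalent on $\C^{d'}$. Then $F_1:=\psi F_0$ satisfies \eqref{E}. There are only finitely many pairs $(\varphi,z)$, so the size of $F_1$ is bounded as required.

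Assume that $\nm{x'}_p\le1$ and $|\varphi(Jx)|\ge2$, and set $t_i:=\chi(\varphi(Jx+2^{i-k}u_i))$. By \eqref{k}, we have $t_1=1$. Since $\chi(\varphi(Jx))=1$, we also have
\[
|t_i-1|\le2^{i-k+1}\nm\varphi_{p'}\nm{u_i}_p .
\]
By \eqref{Jhat} and \eqref{Jinv},
\[
\wh J^{-1}g(\wh J(x,u))=\bigl(z,\ w_1,\dots,w_{m-1},\ -2^{-k}Jz\bigr),\qquad w_i=2^{k-i}(t_{i+1}-1)Jz .
\]
Thus $\nm{w_i}_p\le\ell\nm{u_{i+1}}_p$ for $i<m$, while $\nm{2^{-k}Jz}_p\le\tau/2$. So (d) follows from \eqref{head}, with $w:=(w_1,\dots,w_{m-1},0)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S6}

\subsection{Construction of the matrix}
Let $(z_l)_{l\ge0}$ be an enumeration of the non-zero finitely supported vectors with coordinates in $\mathbb Q+i\mathbb Q$. We define by induction models $(H_n,D_n,J_n)$ of size $d_n$ and numbers $M_n$, starting from $H_0=D_0=(1/4)$, $J_0=(1)$ and $M_0=1$. Given these data at stage $n$, we make the following choices.

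\smallskip
- We set $\kappa_n:=\max(\tn{J_n},\tn{J_n^{-1}})$.

\smallskip
- We let $A\mapsto f_{n,A}$ be given by Lemma \ref{small} for $D_n$ and $\eta=1$.

\smallskip
- We choose $C_n\ge2^n$ such that \eqref{lip} holds for these polynomials with $r=1$ and $C=C_n$. We also require that $\tn{(\lambda-H_n)^{-1}}\le C_n$ and $\tn{(\lambda-D_n)^{-1}}\le C_n$ whenever $\dist(\lambda,[0,1])\ge2^{-n}$.

\smallskip
- We choose $0<\tau_n\le2^{-n-5}/(C_n\kappa_n)$, with $\tau_n\le\tau_{n-1}/2$ if $n\ge1$.

\smallskip
- We choose a finite set $\Phi_n$ of functionals on $\C^{d_n}$ such that every $\varphi_0$ with $\nm{\varphi_0}_\infty\le6\kappa_n$ satisfies $\nm{\varphi-\varphi_0}_1\le1/\kappa_n$ for some $\varphi\in\Phi_n$. We set $\cZ_n:=\{z_0,\dots,z_n\}\cap\C^{d_n}$.

\smallskip
Proposition \ref{step}, applied with $M_n$, $\tau_n$, $\Phi_n$ and $\cZ_n$, then gives $m_n$, $\Lambda_n$, the model $(H_{n+1},D_{n+1},J_{n+1})$ and the number $M_{n+1}$. Since $\sum_n\tau_n\le1/16$, all the entries of the matrices $\Lambda_n$ lie in $[3/16,5/16]$.

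For each $n$, start from the pair $(H_n,D_n)$ and apply successively the operations
\[
(H,D)\longmapsto\bigl(H\oplus D^{[m_N]}\oplus\Lambda_N,\ D^{[m_N+1]}\oplus\Lambda_N\bigr),\qquad N=n,n+1,\dots
\]
The first components of the resulting pairs are the upper left corners of an infinite non-negative matrix
\[
T_n=H_n\oplus B_n ,
\]
where $B_n$ is a direct sum of copies of $D_n$ and of scalars from $[0,1]$. The difference $T_{n+1}-T_n$ is the direct sum of $H_{n+1}-(H_n\oplus D_n^{[m_n]}\oplus\Lambda_n)$, of copies of $D_{n+1}-(D_n^{[m_n+1]}\oplus\Lambda_n)$, and of zeros. So $T_{n+1}\approx_{\tau_n}T_n$. Hence $T_n$ converges to a non-negative matrix $T_\infty$, and
\begin{equation}\label{close}
\tn{T_\infty-T_n}\le2\tau_n\le2^{-n-4}/C_n .
\end{equation}
The matrix $T_0$ is diagonal with entries at most $5/16$, so $\tn{T_n}\le3/8$ for all $n\le\infty$. In particular, these matrices act on each of the spaces $X$. If $\dist(\lambda,[0,1])\ge2^{-n}$, then $\tn{(\lambda-T_n)^{-1}}\le C_n$, so $\lambda-T_\infty$ is invertible by \eqref{close}. Therefore the spectrum of $T_\infty$ on $X$ is contained in $[0,3/8]$.

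\subsection{Every non-zero vector is cyclic}
Fix the space $X$, with exponent $p$; in this subsection $\nm\cdot$ means $\nm\cdot_p$. Let $x\in X$ with $\nm x=1$, and let $E$ be the closed linear span of its orbit under $T_\infty$. We fix $z=z_l$ and show that $z\in E$. This will prove that $T_\infty$ is transitive.

Let $x_n\in\C^{d_n}$ consist of the first $d_n$ coordinates of $x$, and write $x_{n+1}=(x_n,u_n,r_n)$ as in Proposition \ref{step}. Choose $n_0\ge l$ such that $z\in\C^{d_{n_0}}$ and $\nm{x_{n_0}}\ge1/2$. For $n\ge n_0$, set
\[
\alpha_n:=\nm{J_nx_n}\qquad\text{and}\qquad\beta_n:=\nm{J_nz}.
\]
Then $1/(2\kappa_n)\le\alpha_n\le\kappa_n$ and $\beta_n\ge\nm z/\kappa_n$.

\begin{claim}\label{ratio}
The number $Q:=\sup_{n\ge n_0}\beta_n/\alpha_n$ is finite.
\end{claim}

\begin{proof}[Proof of Claim \ref{ratio}]
By Proposition \ref{step} (b), there is $\rho_n\ge1$ such that
\[
\alpha_{n+1}\ge\rho_n\alpha_n(1-2\kappa_n\tau_n)\qquad\text{and}\qquad\beta_{n+1}\le\rho_n\beta_n(1+\kappa_n\tau_n).
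\]
The claim follows, since $\kappa_n\tau_n\le2^{-n-5}$.
\end{proof}

Set $L:=16Q+1$. The point of the next claim is that $L$ does not depend on $n$.

\begin{claim}\label{dist}
For every $n\ge n_0$, we have $\dist(z,E)\le L\nm{x-x_n}+2\tau_n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{dist}]
Choose a functional $\varphi_0$ with $\varphi_0(J_nx_n)=3$ and $\nm{\varphi_0}_{p'}=3/\alpha_n\le6\kappa_n$. Let $\varphi\in\Phi_n$ satisfy $\nm{\varphi-\varphi_0}_1\le1/\kappa_n$. Since $\alpha_n\le\kappa_n$, we get
\[
|\varphi(J_nx_n)|\ge2\qquad\text{and}\qquad\nm\varphi_{p'}\le4/\alpha_n .
\]
In particular, $4\nm\varphi_{p'}\nm{J_nz}\le16Q$.

Let $F_{n+1}$ be the $p$-control for $D_{n+1}$ associated with $(\varphi,z)$ by Proposition \ref{step} (d). For $N>n$, let $F_{N+1}$ be obtained from $F_N$ by Proposition \ref{step} (c). Then, for all $N>n$,
\[
\ell(F_N)\le L\qquad\text{and}\qquad b(F_N)\le M_{n+1}+1 .
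\]
Set $y_n:=z$ and $y_N:=\Gamma_{F_N}(x_N)$ for $N>n$. For every $N\ge n$, there is a vector $w_N$, supported on the coordinates of $u_N$, such that
\[
\nm{w_N}\le L\nm{u_N}\qquad\text{and}\qquad\nm{y_{N+1}-y_N-w_N}\le\tau_N .
\]
These blocks of coordinates are pairwise disjoint. Hence
\begin{equation}\label{yz}
\nm{y_N-z}\le L\nm{x-x_n}+2\tau_n\qquad\text{for all }N>n .
\end{equation}

Now let $N>n$, and set $A:=F_N(J_Nx_N)\in\cN(D_N)$ and $f:=f_{N,A}$. Then $f(H_N)x_N=y_N$. Since $f(D_N)=A$ and $|f|\le\nm A$ on $[0,1]$, we have $\nm{f(B_N)}\le\nm A$. Also $\nm{f(T_\infty)-f(T_N)}\le2^{-N}\nm A$, by \eqref{lip} and \eqref{close}. Therefore
\[
\nm{f(T_\infty)x-y_N}\le(M_{n+1}+1)\bigl(\nm{x-x_N}+2^{-N}\bigr).
\]
As $n$ is fixed, the right-hand side tends to $0$ when $N\to\infty$. Since $f(T_\infty)x\in E$, the claim follows from \eqref{yz}.
\end{proof}

Letting $n\to\infty$ in Claim \ref{dist}, we obtain $z\in E$. So $T_\infty$ is transitive on $X$.

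\subsection{Making all entries positive}
Set $T:=\sum_{n\ge1}T_\infty^n$. Then $\tn T\le3/5$, and the spectrum of $T$ on $X$ is contained in $[0,3/5]$. Since $T_\infty=\sum_{n\ge1}(-1)^{n-1}T^n$, every subspace invariant under $T$ is invariant under $T_\infty$. Thus $T$ is transitive on every $X$.

Finally, let $(e_j)$ be the canonical basis, and fix $j$. The closed span of those $e_i$ for which the entry $(i,j)$ of $T$ is positive is invariant under $T_\infty$. It is non-zero, because a transitive operator is injective. So it is the whole space. Hence $T$ is strictly positive, and the proof of Theorem \ref{main} is complete.\qed

\section{Further remarks and questions}\label{S7}

Two features of Theorem \ref{main} cannot be improved. The spectrum cannot be reduced to $\{0\}$, by \cite{AAB}. Nor can all the column sums be equal to $1$, since the vectors of $\ell_1$ with zero sum would then form an invariant hyperplane.

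Theorem \ref{main} says nothing about \emph{typical} positive contractions. Our starting matrix could be replaced by any small strictly positive matrix with positive eigenvalues, but the method requires real spectra. This suggests the following question.

\begin{question}
Are the transitive positive contractions on $\ell_p$, $1<p<\infty$, dense in the set of all positive contractions for the Strong Operator Topology?
\end{question}

Because its row and column sums are at most $1$, the matrix $T$ acts on every Banach space with a symmetric basis. Our proof uses the $\ell_p$-norm in order to pass from the slots to their direct sum with no loss in the Lipschitz constants.

\begin{question}
Does every Banach space with a symmetric basis support a transitive positive operator?
\end{question}

In view of the results of \cite{Gr} on tridiagonal matrices, one may also ask how sparse a counterexample can be.

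\begin{question}
Is there a transitive positive operator on $\ell_2$ whose matrix has only finitely many non-zero diagonals?
\end{question}

Lastly, Lemma \ref{small} depends on the fact that the spectrum surrounds no point. Some restriction of this kind is unavoidable on $\ell_2$: by the Brown--Chevreau--Pearcy Theorem \cite{BCP}, a Hilbert space contraction whose spectrum contains the unit circle is never transitive. The lack of an analogue on $\ell_p$ was pointed out in \cite{GMM}, and we have not been able to decide even the case of positive operators.

\begin{question}
Let $1<p<\infty$, $p\neq2$. Does every positive contraction on $\ell_p$ whose spectrum contains the unit circle have a non-trivial invariant subspace?
\end{question}

\end{document}
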